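\documentclass[reqno, 11pt, a4paper]{amsart}
\usepackage{amsmath, amssymb, enumerate}
\usepackage[top=3cm, bottom=3cm, left=2.5cm, right=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=purple]{hyperref}
\allowdisplaybreaks

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{assum}[theo]{Assumption}
\newtheorem{exam}[theo]{Example}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\I}{\mathcal I}
\newcommand{\D}{\mathsf D}
\newcommand{\bk}{\mathbf k}
\newcommand{\bE}{\mathbf E}
\newcommand{\e}{\mathrm e}
\newcommand{\od}{\mathrm d}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ep}{\varepsilon}
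\newcommand{\lee}{\leqslant}
\newcommand{\gee}{\geqslant}

\begin{document}

\title[Pathwise non-uniqueness in random incompressible flows]{Pathwise non-uniqueness for Brownian motion in self-similar random incompressible flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Brownian motion in $\R^d$, $d\gee 2$, advected by the divergence of a time-independent, self-similar random stream matrix with Hurst exponent $H\in(0,1)$. For almost every realization of the field and every starting point, the equation has a unique weak solution but no strong solution. Moreover, there are two solutions with the same starting point and the same noise whose distance is $t^{1/(2-2H)+o(1)}$ as $t\downarrow0$. This answers a question of Hess-Childs and Rowan. The proof discretizes the difference of two solutions along a random time-net. On each interval of the net we use a martingale representation with explicit integrand, and the error made by freezing the separation in this integrand is controlled through a weighted BMO estimate.
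\end{abstract}

\maketitle

\section{Introduction}

This article deals with diffusions whose drift is a divergence-free distribution. Two questions arise for such an equation: whether it determines the law of the solution, and whether the solution is a function of the driving noise. For the random drifts used to model rough incompressible flows, we show that the first answer is positive and the second one is negative.

We begin with the objects that enter the main result. Let $d\gee2$, $\nu>0$, and let $W$ be a standard Brownian motion in $\R^d$. A \textit{stream matrix} is a continuous map $k$ from $\R^d$ to the skew-symmetric $d\times d$ matrices. It defines the drift $b=\nabla\cdot k$, that is, $b_j=\sum_i\partial_ik_{ij}$ in the sense of distributions, and we consider
\begin{align}\label{eq:SDE}
\od X_t=b(X_t)\od t+\sqrt{2\nu}\,\od W_t,\qquad X_0=x.
\end{align}
Let $\K^\gamma$ be the class of bounded and $\gamma$-H\"older continuous stream matrices, and set $\K^{H-}:=\bigcap_{0<\gamma<H}\K^\gamma$. For $k\in\K^\gamma$ the drift has the negative regularity $C^{\gamma-1}$. Solutions of \eqref{eq:SDE} are understood in the sense of Definition \ref{defi:solution}.

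\subsection{Non-uniqueness for generic drifts}
For bounded measurable drifts, pathwise uniqueness is due to Zvonkin \cite{Zv74} and Veretennikov \cite{Ve81}. Weak well-posedness extends to drifts in $C^{-\rho}$ with $\rho<\frac12$, see \cite{FIR17}, and up to $\rho<1$ in the divergence-free case, see \cite{GP24,HZ23}. On the real line pathwise uniqueness also persists for $\rho<\frac12$, see \cite{BC01}.

Hess-Childs and Rowan \cite{HR26} showed that the last fact does not carry over to the plane. For each $\rho\in(0,\frac12)$ they designed a drift in $L^\infty_tC^{-\rho}_x$ with weak but not pathwise uniqueness. Their drift depends on time and is smooth for $t>0$, so that all the branching is produced at the initial time. In \cite[Section 1.4]{HR26} they raise, as a considerably harder problem, the question of this phenomenon for the generic fields of negative regularity studied by Armstrong, Bou-Rabee and Kuusi \cite{ABK26}. Those fields are time-independent, statistically homogeneous and self-similar.

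Theorem \ref{theo:main} answers this question. Our hypotheses, collected in Assumption \ref{assum:field}, are modelled on the multiscale fields of \cite{ABK26}. They require neither Gaussianity nor isotropy, and $H$ need not be small. The basic example is a matrix whose entries above the diagonal are independent fractional Brownian fields.

\begin{theo}\label{theo:main}
Let $d\gee2$, $H\in(0,1)$, and let $\bk$ be a random stream matrix satisfying Assumption \ref{assum:field}. Then almost every realization of $\bk$ has the following properties, simultaneously for all $x\in\R^d$, $\nu>0$ and all $k\in\K^{H-}$ which coincide with $\bk$ near $x$:
\begin{enumerate}[\rm(1)]
\item\label{item:weak} Equation \eqref{eq:SDE} has a weak solution, and the law of $(X,W)$ is unique. It is the limit of the laws of $(X^n,W)$, where $X^n$ solves the equation with mollified drift.
\item\label{item:pair} On some filtered probability space there are two weak solutions $(X,W)$ and $(X',W)$, both started at $x$, such that
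\begin{align}\label{eq:richardson}
\lim_{t\downarrow0}\frac{\log|X_t-X'_t|}{\log t}=\frac1{2(1-H)}\quad\mbox{a.s.}
\end{align}
In particular, pathwise uniqueness fails on every interval $[0,t]$.
\item\label{item:strong} For every $t>0$, the conditional law of $X|_{[0,t]}$ given $W$ is a.s. not a Dirac measure. Hence there is no strong solution, and no subsequence of $(X^n)$ converges in probability in $C([0,t];\R^d)$.
\end{enumerate}
\end{theo}

One may take $k=\chi\bk$ with a smooth cut-off $\chi$. The cut-off only removes the growth of $\bk$ at infinity, and it has no influence on the solution near $x$, see Remark \ref{rema:local}. Item \eqref{item:weak} is known in substance and is proved here for completeness. The new assertions are Items \eqref{item:pair} and \eqref{item:strong}.

In comparison with \cite{HR26}, the drift is autonomous, it is a typical sample of a natural random field, and its regularity $H-1$ ranges over the whole interval $(-1,0)$. Letting $H\uparrow1$ shows that the Zvonkin--Veretennikov theorem is sharp in the H\"older scale already for time-independent drifts. The exponent in \eqref{eq:richardson} is the largest possible rate of separation, see Proposition \ref{prop:BMO}. Among related recent works, Luo and Zhao \cite{LZ26} construct a time-dependent divergence-free drift in $L^\infty_tL^d_x$ without strong solution, and Colombo, Hess-Childs and Rowan \cite{CHR26} investigate uniqueness for random velocity fields of positive H\"older regularity. Our result concerns short times at fixed $\nu$. We make no claim about the limit $\nu\downarrow0$.

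\subsection{Discretization of the separation via weighted BMO}
Our use of weighted BMO follows the work of Thuan \cite{Th20} on hedging in exponential L\'evy models. There, a functional $f(X_T)$ is written as a stochastic integral with an explicit integrand, and the integrand is frozen along a time-net that is enlarged by the times of relatively large jumps. Only conditional second moments of the error are estimated. Higher moments then follow from the weighted BMO inequality of Geiss \cite{Ge05}.

We apply a similar discretization to the separation $Z=X'-X$ of two solutions with the same noise, for which no semimartingale decomposition is available. If $|Z|=r$, we choose the next time step slightly shorter than $r^{2-2H}$ and end it early in case of a relatively large move of $Z$. During such a step $Z$ hardly changes, so it can be frozen in the explicit integrand. On the other hand, $X$ travels much farther than $r$ and averages the field. As a result, $Z$ behaves like a diffusion with a deterministic generator $\nabla\cdot\D(z)\nabla$, where $\D(z)$ is of size $|z|^{2H}$. This diffusion leaves the origin at once.

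A generator of this form describes pair separation in the model of Kraichnan \cite{Kr68}, where the velocity is white in time. The splitting of trajectories in that model goes back to \cite{BGK98,LR02}, and its divergence structure is exploited in \cite{Ro24}. Replacing a rapidly sampled field by a white one is the classical diffusion approximation, see, e.g., \cite{KP79}. In our situation it has to hold for a fixed realization, at all points and on all small scales.

\subsection{Structure of the article}
Section \ref{sec:prelim} fixes the notation, the concept of solution and the random fields. Section \ref{sec:representation} contains the martingale representation and weak well-posedness. In Section \ref{sec:discretization} we prove non-uniqueness under a deterministic averaging condition. This condition is verified in Section \ref{sec:random}, which completes the proof of Theorem \ref{theo:main}. Two Lyapunov functions are constructed in Appendix \ref{app:lyapunov}.

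\section{Preliminaries}\label{sec:prelim}

\subsection{General notations}
We write $\|f\|_\infty$ for the supremum norm, $[f]_\gamma$ for the $\gamma$-H\"older seminorm on $\R^d$, and $\delta_zf(y):=f(y+z)-f(y)$. For vector-valued $f$, $\nabla f$ is the Jacobian matrix. We set $A:B:=\sum_{i,j}A_{ij}B_{ij}$ and $\R^d_0:=\R^d\setminus\{0\}$. The kernel of $\e^{t\Delta}$ is $p_t$. The class $\mathcal D$ consists of the $C^1$-functions on $\R^d$ with bounded gradient. The letter $c$ denotes positive constants which may change from line to line, and $A\asymp B$ means $A/c\lee B\lee cA$.

Given $k\in\K^\gamma$, let $k_n$ be its convolutions with a standard sequence of mollifiers and $b_n:=\nabla\cdot k_n$. Then $[k_n]_\gamma\lee[k]_\gamma$ and $[k_n-k]_{\gamma/2}\to0$.

\subsection{Weak solutions}
A linear time change turns $(k,\nu)$ into $(k/\nu,1)$, so from now on $\nu=1$. For smooth $k$ one has $b\cdot\nabla u=\nabla\cdot(k\nabla u)$, and the right-hand side makes sense for continuous $k$. As is customary for distributional drifts (cf. \cite{DD16,FIR17}), we test the equation with solutions of the Kolmogorov equation. Filtrations satisfy the usual conditions, and $\E_{\F_\tau}$ denotes conditional expectation.

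\begin{defi}\label{defi:solution}
Let $k\in\K^\gamma$, let $W$ be an $(\F_t)$-Brownian motion, and let $X$ be continuous and adapted.
\begin{enumerate}[\rm(1)]
\item $(X,W)$ is a \textit{weak solution} if
\begin{align*}
u(t,X_t)=u(0,X_0)+\sqrt2\int_0^t\nabla u(s,X_s)\,\od W_s,\quad t\in[0,T],
\end{align*}
for every $T>0$ and every continuous $u$ on $[0,T]\times\R^d$ such that $\nabla u$ is bounded and continuous and $\partial_tu+\Delta u+\nabla\cdot(k\nabla u)=0$ in the sense of distributions.
\item $(X,X',W)$ is a \textit{pair} if $(X,W)$ and $(X',W)$ are weak solutions for the same filtration. Its \textit{separation} is $Z:=X'-X$.
\end{enumerate}
\end{defi}

By It\^o's formula, the classical solutions for $k_n$ are weak solutions in this sense. Proposition \ref{prop:representation}\eqref{item:drift} shows that every weak solution satisfies \eqref{eq:SDE} with the drift term defined by regularization.

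\subsection{Self-similar random stream matrices}
The field lives on a separate probability space, with expectation $\bE$.

\begin{assum}\label{assum:field}
One has $\bk=\sum_{n\in\mathbb Z}(j_n-j_n(0))$, where the $j_n$ are independent random stream matrices of class $C^2$ such that:
\begin{enumerate}[\rm(a)]
\item $j_n$ has the law of $3^{nH}j_0(3^{-n}\,\cdot)$.
\item $j_0$ is centered and stationary under all translations. There is an $\ell_0<\infty$ such that its restrictions to any two sets at distance at least $\ell_0$ are independent.
\item $\|j_0\|_{C^2([0,1]^d)}$ has finite moments of all orders.
\item\label{item:nondeg} $\bE|e\cdot(\nabla\cdot j_0)(0)|^2>0$ for every $e\in\R^d_0$.
\end{enumerate}
\end{assum}

The series converges locally uniformly a.s., as one sees by estimating $j_n$ for $n<0$ and $\nabla j_n$ for $n\gee0$. For every $p<\infty$,
\begin{align}\label{eq:k-increments}
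(\bE|\bk(y)-\bk(y')|^p)^{1/p}\lee c\sum_n\min\{3^{nH},3^{n(H-1)}|y-y'|\}\lee c|y-y'|^H.
\end{align}
By Kolmogorov's criterion and the Borel--Cantelli lemma, a.s. for every $\gamma<H$ the $\gamma$-H\"older seminorm of $\bk$ on the unit ball around $y$ is $O(1+|y|)$.

\begin{exam}
Let $\phi\neq0$ be smooth, radial and compactly supported, and let $\mathcal W$ be a white noise on $(0,\infty)\times\R^d$. As entries of $j_n$ above the diagonal take independent copies of
\begin{align*}
x\mapsto\int_{3^{n-1}}^{3^n}\int_{\R^d}s^{H-\frac{d+1}2}\phi\Big(\frac{x-y}s\Big)\mathcal W(\od s,\od y).
\end{align*}
Then Assumption \ref{assum:field} holds. These entries of $\bk$ are centered Gaussian fields whose increments have variance $c|x-x'|^{2H}$, so they are fractional Brownian fields.
\end{exam}

\section{Explicit integrands and weak well-posedness}\label{sec:representation}

Throughout this section, $k\in\K^\gamma$ with $\gamma\in(0,1)$. Constants depend on $k$ only through an upper bound for $[k]_\gamma$. A central role is played by the matrix field
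\begin{align}\label{eq:G}
G_t:=\int_0^t\nabla\e^{s\Delta}b\,\od s.
\end{align}

\begin{lemm}\label{lemm:PDE}
For $f\in\mathcal D$ there is a unique continuous solution $u(t,\cdot)=:P_tf$ of $\partial_tu=\Delta u+\nabla\cdot(k\nabla u)$, $u(0,\cdot)=f$, whose gradient is bounded and continuous on each $[0,T]\times\R^d$. Furthermore:
\begin{enumerate}[\rm(1)]
\item\label{item:stability} If $P^n$ corresponds to $k_n$, then $P^n_tf\to P_tf$ and $\nabla P^n_tf\to\nabla P_tf$ uniformly on $[0,T]\times\R^d$.
\item\label{item:TV} If $f$ is bounded, then $\|P_tf-\e^{t\Delta}f\|_\infty\lee ct^{\gamma/2}\|f\|_\infty$ for $t\lee1$.
\item For $t\lee1$, the function $v_t:=P_t\id-\id$ satisfies
\begin{align}
&\|v_t\|_\infty\lee ct^{(1+\gamma)/2},\qquad\|\nabla v_t\|_\infty\lee ct^{\gamma/2},\label{eq:v-1}\\
&[\nabla v_t]_\gamma+[G_t]_\gamma\lee c,\qquad[\nabla v_t-G_t]_\gamma\lee ct^{\gamma/2}.\label{eq:v-2}
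\end{align}
\end{enumerate}
\end{lemm}

\begin{proof}
Put $Bw:=\nabla\cdot(k\nabla w)$ for $w\in\mathcal D$. A constant skew-symmetric matrix does not contribute to $B$. Hence, for any fixed $x_0$,
\begin{align*}
\e^{t\Delta}Bw(x)=\int\nabla p_t(x-y)\cdot(k(y)-k(x_0))\nabla w(y)\,\od y.
\end{align*}
Differentiating in $x$ and then choosing $x_0=x$ gives
\begin{align}\label{eq:B}
\|\nabla^m\e^{t\Delta}Bw\|_\infty\lee c[k]_\gamma\,t^{(\gamma-1-m)/2}\|\nabla w\|_\infty,\quad m=0,1,2.
\end{align}
Let $(\I w)_t:=\int_0^t\e^{(t-s)\Delta}Bw_s\,\od s$ and $N:=\sup_{s\lee t}\|\nabla w_s\|_\infty$. From \eqref{eq:B} and the bound $\int_0^\infty\min\{s^{\gamma/2-1},rs^{(\gamma-3)/2}\}\od s\lee cr^\gamma$ we obtain
\begin{align}\label{eq:I}
\|(\I w)_t\|_\infty\lee cNt^{(1+\gamma)/2},\qquad\|\nabla(\I w)_t\|_\infty\lee cNt^{\gamma/2},\qquad[\nabla(\I w)_t]_\gamma\lee cN.
\end{align}
By uniqueness for the heat equation among functions of linear growth, the Cauchy problem is equivalent to $u_t=\e^{t\Delta}f+(\I u)_t$. In view of \eqref{eq:I}, this equation is uniquely solved by Picard iteration on consecutive intervals of a fixed length.

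Since $B$ is linear in $k$, Item \eqref{item:stability} follows from \eqref{eq:B} with exponent $\gamma/2$ and the singular Gronwall lemma. For bounded $f$, the same lemma applied to
\begin{align*}
\|\nabla u_t\|_\infty\lee ct^{-1/2}\|f\|_\infty+c\int_0^t(t-s)^{\gamma/2-1}\|\nabla u_s\|_\infty\od s
\end{align*}
yields $\|\nabla u_t\|_\infty\lee ct^{-1/2}\|f\|_\infty$ for $t\lee1$. Then \eqref{eq:B} with $m=0$ proves Item \eqref{item:TV}.

Finally, $v=\I(P_\cdot\id)=\I(\id)+\I v$ and $\nabla\I(\id)_t=G_t$. Applying \eqref{eq:I} to $P_\cdot\id$, to $\id$ and then to $v$, we get \eqref{eq:v-1} and \eqref{eq:v-2}.
\end{proof}

The first item below is the counterpart of \cite[Proposition 3.4]{Th20} in our setting.

\begin{prop}\label{prop:representation}
\begin{enumerate}[\rm(1)]
\item\label{item:rep} Let $(X,W)$ be a weak solution, $\tau$ a bounded stopping time and $h\gee0$ bounded and $\F_\tau$-measurable. Then, for $f\in\mathcal D$, a.s.,
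\begin{align}\label{eq:rep}
f(X_{\tau+h})=P_hf(X_\tau)+\sqrt2\int_\tau^{\tau+h}\nabla P_{\tau+h-s}f(X_s)\,\od W_s.
\end{align}
In particular, $(X_{\tau+\cdot},W_{\tau+\cdot}-W_\tau)$ is a weak solution for $(\F_{\tau+t})$.
\item\label{item:drift} For every weak solution and $t\gee 0$, $\int_0^tb_n(X_s)\od s\to X_t-X_0-\sqrt2W_t$ in $L_2$.
\item\label{item:compact} Consider a sequence of pairs, either all for $k$ or the $n$-th one for $k_n$, with convergent deterministic starting points. Then their laws are tight, and every limit is the law of a pair for $k$.
\item\label{item:wp} Pairs exist for all starting points $(x,x')$. The law of a weak solution $(X,W)$ is determined by $X_0=x$.
\end{enumerate}
\end{prop}

\begin{proof}
\eqref{item:rep} If $\tau$ and $h$ take finitely many values, this follows from Definition \ref{defi:solution} with $u(t,\cdot)=P_{T-t}f$. In general we approximate $\tau$ and $h$ from above. The integrands are uniformly bounded and converge a.e., so \eqref{eq:rep} passes to the limit. By Lemma \ref{lemm:PDE}, every test function is of the form $P_{T-t}f$, which gives the last assertion.

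\eqref{item:drift} Use \eqref{eq:rep} for $f=b_n$, $\tau=0$, and integrate over $h\in[0,t]$. With $w^n_t:=\int_0^tP_sb_n\,\od s$, the stochastic Fubini theorem gives
\begin{align*}
\int_0^tb_n(X_s)\od s=w^n_t(X_0)+\sqrt2\int_0^t\nabla w^n_{t-s}(X_s)\,\od W_s.
\end{align*}
One has $w^n_t=\int_0^t\e^{s\Delta}b_n\od s+(\I w^n)_t$, and $v$ solves the same equation with $b$ in place of $b_n$. As in Lemma \ref{lemm:PDE}\eqref{item:stability}, $w^n\to v$ and $\nabla w^n\to\nabla v$ uniformly. It remains to compare with \eqref{eq:rep} for $f=\id$.

\eqref{item:compact} For $f=\id$ and $h\lee1$, \eqref{eq:rep}, \eqref{eq:v-1} and the Burkholder--Davis--Gundy inequality imply
\begin{align}\label{eq:X-moments}
\E_{\F_\tau}|X_{\tau+h}-X_\tau|^p\lee c_ph^{p/2},\quad p\gee 2,
\end{align}
uniformly along the sequence. This proves tightness. Independence of the increments of $W$ from the past is preserved in the limit, so the limiting $W$ is a Brownian motion for the filtration of the limiting triple. The identities of Definition \ref{defi:solution} are preserved by Lemma \ref{lemm:PDE}\eqref{item:stability} and the stability of stochastic integrals under weak convergence \cite[Theorem 2.2]{KP91}.

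\eqref{item:wp} Existence follows by applying Item \eqref{item:compact} to the classical solutions for $k_n$. By \eqref{eq:rep}, $\E_{\F_t}f(X_{t+h})=P_hf(X_t)$, which determines the law of $X$. By Item \eqref{item:drift}, $W$ is a limit of functionals of $X$ that do not depend on the solution.
\end{proof}

\begin{rema}\label{rema:local}
Suppose that $k,k'\in\K^\gamma$ agree near a closed ball centered at $x$. For large $n$, the solutions for $k_n$ and $k'_n$ driven by the same noise agree until they leave the ball. A joint limit in law couples the weak solutions for $k$ and $k'$ in the same way. Therefore the equation for a locally H\"older stream matrix, such as $\bk$, has a well-defined law up to the exit time of any ball, and this law does not depend on the cut-off.
\end{rema}

\section{Discretization of the separation process}\label{sec:discretization}

\subsection{Setting}
We fix $H\in(0,1)$ and a deterministic $k\in\K^{H-}$. For a pair $(X,X',W)$ we abbreviate $\E_0:=\E_{\F_0}$ and $\|\xi\|_{p,0}:=(\E_0|\xi|^p)^{1/p}$. Constants may depend on $k$, but never on the pair. Subtracting the identities \eqref{eq:rep} for $X'$ and $X$ with $f=\id$, we get
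\begin{align}\label{eq:Z-rep}
Z_{\tau+h}-Z_\tau=v_h(X'_\tau)-v_h(X_\tau)+\sqrt2\int_\tau^{\tau+h}\big[\nabla v_{\tau+h-s}(X'_s)-\nabla v_{\tau+h-s}(X_s)\big]\od W_s.
\end{align}

\subsection{A weighted BMO estimate}
The next lemma is the continuous case of an inequality from \cite{Ge05}, see also \cite[Proposition 5.3]{Th20}. We include the short proof because we need it conditionally on $\F_0$.

\begin{lemm}\label{lemm:JN}
Let $Y$ and $\Phi\gee0$ be continuous and adapted on $[0,h]$, with $Y_0=0$. Assume that $\E_{\F_\rho}|Y_h-Y_\rho|\lee\Phi_\rho$ for all stopping times $\rho\lee h$. Then $Y^*:=\sup|Y|$ and $\Phi^*:=\sup\Phi$ satisfy $\|Y^*\|_{p,0}\lee c_p\|\Phi^*\|_{p,0}$ for $p\gee1$.
\end{lemm}

\begin{proof}
For $\mu,\eta>0$ and $i=1,2$, let $\rho_i:=h\wedge\inf\{t:|Y_t|\gee i\mu\}$. The event $A_i:=\{|Y_{\rho_i}|\gee i\mu,\ \Phi_{\rho_i}\lee\eta\mu\}$ belongs to $\F_{\rho_i}$ and is contained in $\{Y^*\gee\mu\}$. If $Y^*\gee2\mu$ and $\Phi^*\lee\eta\mu$, then both $A_i$ occur and $|Y_h-Y_{\rho_1}|+|Y_h-Y_{\rho_2}|\gee\mu$. Therefore
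\begin{align*}
\p(Y^*\gee2\mu,\ \Phi^*\lee\eta\mu\,|\,\F_0)\lee2\eta\,\p(Y^*\gee\mu\,|\,\F_0).
\end{align*}
Take $\eta=2^{-p-2}$, integrate against $p\mu^{p-1}\od\mu$ over $(0,N)$, absorb the right-hand side, and let $N\to\infty$.
\end{proof}

\begin{prop}\label{prop:BMO}
For $\gamma\in(0,H)$, $p\gee1$ and $h\in(0,1]$, every pair satisfies
\begin{align*}
\Big\|\sup_{t\lee h}|Z_t-Z_0|\Big\|_{p,0}\lee c\sqrt h\,\big(|Z_0|+h^{\frac1{2-2\gamma}}\big)^\gamma.
\end{align*}
\end{prop}

\begin{proof}
Put $\varrho:=h^{1/(2-2\gamma)}$, so that $\varrho=\sqrt h\varrho^\gamma$. Interpolation in \eqref{eq:v-1} gives $[v_t]_\gamma\lee c\sqrt t$. Let $\rho\lee h$ be a stopping time and
\begin{align*}
m:=\frac1h\,\E_{\F_\rho}\int_0^h|Z_{\rho+t}-Z_\rho|^2\od t,
\end{align*}
which is finite by \eqref{eq:X-moments}. For any $\F_\rho$-measurable $s\in[0,h]$, we use \eqref{eq:Z-rep}, \eqref{eq:v-2}, the It\^o isometry and Jensen's inequality to find
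\begin{align*}
\E_{\F_\rho}|Z_{\rho+s}-Z_\rho|^2\lee ch|Z_\rho|^{2\gamma}+c\,\E_{\F_\rho}\int_0^h|Z_{\rho+t}|^{2\gamma}\od t\lee ch(|Z_\rho|^2+m)^\gamma.
\end{align*}
Averaging over $s$ shows that $m\lee ch(|Z_\rho|^2+m)^\gamma$, hence $m\lee|Z_\rho|^2+c\varrho^2$. The choice $s=h-\rho$ now shows that Lemma \ref{lemm:JN} applies to $Y:=Z-Z_0$ with the weight $\Phi:=c\sqrt h(|Z|+\varrho)^\gamma$.

Thus $y:=\|Y^*\|_{p,0}$ satisfies $y\lee c\sqrt h(|Z_0|+\varrho+y)^\gamma$, and $y$ is finite by \eqref{eq:X-moments} and Kolmogorov's criterion. If $y\lee|Z_0|+\varrho$, this is the assertion. Otherwise $y\lee c\sqrt hy^\gamma$, so that $y\lee c\varrho=c\sqrt h\varrho^\gamma$.
\end{proof}

\subsection{One-step approximation}
We set $\kappa:=H(1-H)/8$ and define the step size by
\begin{align}\label{eq:step}
h(z):=3^{-2m(1-H+\kappa)}\quad\mbox{if }3^{-m-1}<|z|\lee3^{-m},\ m=0,1,\ldots
\end{align}
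Thus $\sqrt{h(z)}\asymp|z|^{1-H+\kappa}$. With $G$ from \eqref{eq:G}, let
\begin{align}\label{eq:Q}
Q_h(x,z):=\frac1h\int_0^h\e^{s\Delta}\big[(\delta_zG_{h-s})(\delta_zG_{h-s})^\top\big](x)\,\od s.
\end{align}

\begin{defi}\label{defi:class}
The class $\mathcal C_H$ consists of the locally $H$-H\"older continuous maps $\D$ from $\R^d_0$ to the symmetric positive definite matrices such that $\D(3z)=3^{2H}\D(z)$ and $\sum_i\partial_i\D_{ij}=0$ in the sense of distributions for all $j$.
\end{defi}

\begin{assum}\label{assum:averaging}
There are an open ball $O\subset\R^d$ and a $\D\in\mathcal C_H$ such that
\begin{align*}
\sup_{x\in O}|Q_{h(z)}(x,z)-\D(z)|=o(|z|^{2H})\quad\mbox{as }z\to0.
\end{align*}
\end{assum}

For a pair with $0<|Z_0|\lee1$, the first step of the time-net ends at
\begin{align}\label{eq:sigma}
\sigma:=h(Z_0)\wedge\inf\{t\gee0:|Z_t-Z_0|\gee|Z_0|/2\}.
\end{align}

\begin{prop}\label{prop:one-step}
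Let Assumption \ref{assum:averaging} hold. Let $\Psi\in C^{2,H}_{\mathrm{loc}}(\R^d_0)$ satisfy $\Psi(3z)=3^\theta\Psi(z)$ for some $\theta\in\R$. Then, on $\{X_0\in O\}$ and with $z:=Z_0\neq0$,
\begin{align*}
\E_0\Psi(Z_\sigma)=\Psi(z)+h(z)\big[\D(z):\nabla^2\Psi(z)+o(|z|^{\theta+2H-2})\big]\quad\mbox{as }z\to0,
\end{align*}
where the error bound is deterministic and the same for all pairs.
\end{prop}

\begin{proof}
Write $x:=X_0$, $r:=|z|$, $h:=h(z)$, and choose $\gamma:=H-\ep$ with $\ep:=H\kappa/16$. Then $\gamma\gee H/2$, and
\begin{align}\label{eq:scales}
h\asymp r^{2-2H+2\kappa},\qquad h^{\gamma/2}\lee cr^{\gamma(1-H)}\lee cr^{4\kappa},\qquad h^{\frac1{2-2\gamma}}\lee cr.
\end{align}
Let $Y:=Z_h-z$ and $Y^*:=\sup_{t\lee h}|Z_t-z|$. Since $h$ takes countably many values, Proposition \ref{prop:BMO} applies and gives
\begin{align}\label{eq:Y-star}
\|Y^*\|_{p,0}\lee c_p\,r^{1+\kappa-\ep}\lee c_p\,r^{1+\kappa/2}.
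\end{align}

\smallskip
\textit{Step 1: The mean.} By \eqref{eq:Z-rep}, $Y=\delta_zv_h(x)+M$, where $M$ is a stochastic integral with $\E_0M=0$. From \eqref{eq:v-1} and \eqref{eq:scales},
\begin{align}\label{eq:mean}
|\E_0Y|=|\delta_zv_h(x)|\lee cr^{1+4\kappa}.
\end{align}

\smallskip
\textit{Step 2: Freezing the separation.} We write $M=\sqrt2\int_0^h(\delta_zG_{h-s}(X_s)+R_s)\,\od W_s$. Since $X'_s=X_s+Z_s$, the bounds \eqref{eq:v-2} yield
\begin{align*}
|\delta_zG_{h-s}|\lee cr^\gamma,\qquad|R_s|\lee c|Z_s-z|^\gamma+ch^{\gamma/2}|Z_s|^\gamma.
\end{align*}
By \eqref{eq:scales} and \eqref{eq:Y-star}, $\|R_s\|_{2,0}\lee cr^{\gamma+H\kappa/4}$. Hence the It\^o isometry gives
\begin{align*}
\E_0MM^\top=2\int_0^h\E_0\big[(\delta_zG_{h-s})(\delta_zG_{h-s})^\top(X_s)\big]\od s+O(hr^{2\gamma+H\kappa/4}).
\end{align*}
According to \eqref{eq:rep} and Lemma \ref{lemm:PDE}\eqref{item:TV}, the conditional law of $X_s$ given $\F_0$ differs from $p_s(x-y)\od y$ by at most $cs^{\gamma/2}$ in total variation. Replacing the former by the latter costs $O(hr^{2\gamma+4\kappa})$ and produces $2hQ_h(x,z)$. We have $2\gamma+H\kappa/4=2H+H\kappa/8$. So Assumption \ref{assum:averaging} and \eqref{eq:mean} lead to
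\begin{align}\label{eq:covariance}
\E_0YY^\top=2h\D(z)+o(r^{2+2\kappa}).
\end{align}

\smallskip
\textit{Step 3: Taylor expansion.} Let $\Pi(w):=\Psi(z)+\nabla\Psi(z)w+\frac12\nabla^2\Psi(z):ww^\top$. By homogeneity, $|\nabla^i\Psi(z)|\lee cr^{\theta-i}$ for $i\lee2$. We claim that
\begin{align*}
|\Psi(Z_\sigma)-\Pi(Y)|\lee cr^\theta(Y^*/r)^{2+H}.
\end{align*}
If $Y^*<r/2$, then $\sigma=h$ and this is Taylor's formula. If $Y^*\gee r/2$, then $|Z_\sigma|\asymp r$, and both terms on the left are bounded by $cr^\theta(Y^*/r)^2$. This proves the claim.

Since $(2+H)(\kappa-\ep)>2\kappa$, \eqref{eq:Y-star} implies $\E_0\Psi(Z_\sigma)=\E_0\Pi(Y)+o(r^{\theta+2\kappa})$. Inserting \eqref{eq:mean} and \eqref{eq:covariance}, and noting that $r^{\theta+2\kappa}\asymp hr^{\theta+2H-2}$, we obtain the assertion.
\end{proof}

\subsection{A general non-uniqueness result}
Set $a:=\frac d2-1+H$, which is positive because $d\gee2$. For $R>0$ define
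\begin{align*}
\zeta_R:=\inf\{t\gee0:|Z_t|\gee R\mbox{ or }X_t\notin O\}.
\end{align*}

\begin{lemm}\label{lemm:escape}
Under Assumption \ref{assum:averaging} there is an $R_0>0$ such that, for every pair, on $\{Z_0\neq0\}$,
\begin{align}
\E_0\zeta_R&\lee cR^{2-2H},\quad 0<R\lee R_0,\label{eq:exit}\\
\p\Big(\inf_{t\lee\zeta_{R_0}}|Z_t|\lee\eta|Z_0|\,\Big|\,\F_0\Big)&\lee c\eta^a,\quad\eta>0.\label{eq:return}
\end{align}
\end{lemm}

\begin{proof}
Let $V\asymp|z|^{-a}$ and $U\asymp|z|^{2-2H}$ be the functions from Lemma \ref{lemm:lyapunov}. By Proposition \ref{prop:one-step}, there are $R_0\in(0,1]$ and $c_0>0$ such that, if $X_0\in O$ and $0<|Z_0|\lee R_0$, then
\begin{align}\label{eq:drift-ineq}
\E_0V(Z_\sigma)\lee V(Z_0),\qquad\E_0U(Z_\sigma)\gee U(Z_0)+c_0h(Z_0).
\end{align}
Fix $R\lee R_0$. We may assume that $\zeta_R>0$. Define the time-net by $\tau_0:=0$ and $\tau_{n+1}:=\tau_n+\sigma_n$. Here $\sigma_n$ is the time \eqref{eq:sigma} of the pair shifted by $\tau_n$ if $\tau_n<\zeta_R$, and $\sigma_n:=0$ otherwise. On $[\tau_n,\tau_{n+1}]$ one has
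\begin{align}\label{eq:comparable}
\tfrac12|Z_{\tau_n}|\lee|Z_t|\lee\tfrac32|Z_{\tau_n}|.
\end{align}
In particular, $0<|Z_{\tau_n}|\lee\frac32R$ for all $n$.

The shifted pairs are pairs by Proposition \ref{prop:representation}\eqref{item:rep}, so \eqref{eq:drift-ineq} can be used at each $\tau_n<\zeta_R$. First, $V(Z_{\tau_n})$ is a positive supermartingale. The maximal inequality gives
\begin{align}\label{eq:maximal}
\p\Big(\inf_n|Z_{\tau_n}|\lee2\eta|Z_0|\,\Big|\,\F_0\Big)\lee c\eta^a,
\end{align}
and hence $\inf_n|Z_{\tau_n}|>0$ a.s. Secondly, summing the inequalities for $U$ yields
\begin{align*}
c_0\,\E_0\sum_{n:\,\tau_n<\zeta_R}h(Z_{\tau_n})\lee\sup_{0<|z|\lee3R/2}U(z)\lee cR^{2-2H}.
\end{align*}
The terms of this sum are a.s. bounded away from zero, so there are only finitely many of them. Thus the net covers $[0,\zeta_R]$, and $\zeta_R$ is bounded by the sum. This proves \eqref{eq:exit}. For $R=R_0$, \eqref{eq:comparable} and \eqref{eq:maximal} imply \eqref{eq:return}.
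\end{proof}

\begin{theo}\label{theo:deterministic}
If $k\in\K^{H-}$ satisfies Assumption \ref{assum:averaging}, then Items \eqref{item:pair} and \eqref{item:strong} of Theorem \ref{theo:main} hold for $\nu=1$ and every $x\in O$.
\end{theo}

\begin{proof}
\textit{Step 1: Construction.} Take pairs started at $(x,x+z_n)$ with $0\neq z_n\to0$. By Proposition \ref{prop:representation}\eqref{item:compact}, a subsequence converges in law to a pair $(X,X',W)$ started at $(x,x)$. The event $\{\zeta_R>t\}$ is open in the path space. Therefore \eqref{eq:exit} and the portmanteau theorem show that the limit satisfies
\begin{align}\label{eq:limit-exit}
\p(\zeta_R>t)\lee cR^{2-2H}/t,\quad R\lee R_0,\ t>0.
\end{align}

\smallskip
\textit{Step 2: Lower bound.} Let $\eta\in(0,1-H)$, $R_n:=2^{-n}R_0$ and $t_n:=R_n^{2-2H-\eta}$. By \eqref{eq:limit-exit} and the Borel--Cantelli lemma, a.s. $\zeta_{R_n}\lee t_n$ for large $n$. Since $\zeta_{R_0}>0$ by continuity, we also have $\zeta_{R_n}<\zeta_{R_0}\wedge1$ for large $n$. On this event $|Z_{\zeta_{R_n}}|=R_n$.

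We apply \eqref{eq:return} to the pair shifted by $\zeta_{R_n}\wedge1$. The probability that the preceding event occurs and $|Z|$ falls to $R_n^{1+\eta}$ during $[\zeta_{R_n},\zeta_{R_0}]$ is at most $cR_n^{a\eta}$, which is summable. Hence, a.s. for all large $n$, $|Z_t|\gee R_n^{1+\eta}$ on $[t_n,t_{n-1}]$. Letting $\eta\downarrow0$, we get
\begin{align*}
\limsup_{t\downarrow0}\frac{\log|Z_t|}{\log t}\lee\frac1{2-2H}\quad\mbox{a.s.}
\end{align*}

\smallskip
\textit{Step 3: Upper bound.} As $Z_0=0$, Proposition \ref{prop:BMO} gives $\E\sup_{s\lee t}|Z_s|\lee ct^{1/(2-2\gamma)}$ for every $\gamma<H$. We use the Borel--Cantelli lemma along $t=2^{-n}$ and let $\gamma\uparrow H$. This bounds the lower limit from below by $1/(2-2H)$ and completes the proof of \eqref{eq:richardson}.

\smallskip
\textit{Step 4: Absence of strong solutions.} By Proposition \ref{prop:representation}\eqref{item:wp}, $X|_{[0,t]}$ and $X'|_{[0,t]}$ have the same conditional law given $W$. On the event where this law is a Dirac measure, the two paths coincide a.s. This event is null by \eqref{eq:richardson}. Since the joint law is unique, the same holds for every weak solution.

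Finally, a limit in probability of a subsequence of $X^n|_{[0,t]}$ would be a function of $W$. By Proposition \ref{prop:representation}\eqref{item:compact}, its joint law with $W$ would be that of the weak solution, which we have just excluded.
\end{proof}

\section{Application to self-similar random fields}\label{sec:random}

\subsection{The effective diffusivity}
Let $\bk$ satisfy Assumption \ref{assum:field}. In this section $\|\cdot\|_p$ is the $L_p$-norm with respect to the field, $p\gee2$, and $r:=|z|$. Unless stated otherwise, $G_t$ and $Q_h$ are built from $\bk$. They are well defined because $\bk$ and its local H\"older seminorms grow polynomially.

The entries of $g_s:=\nabla\e^{s\Delta}(\nabla\cdot\bk)$ are sums of convolutions of entries of $\bk$ with second derivatives of $p_s$. Thus \eqref{eq:k-increments} gives $\|g_s(y)\|_p\lee cs^{H/2-1}$ and $\|\nabla g_s(y)\|_p\lee cs^{(H-3)/2}$. Consequently, $\Gamma(y,z):=\int_0^\infty\delta_zg_s(y)\od s$ converges in $L_p$, is stationary in $y$, and satisfies
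\begin{align}\label{eq:Gamma}
\|\Gamma(y,z)\|_p+\|\delta_zG_t(y)\|_p\lee cr^H,\qquad\|\Gamma(y,z)-\delta_zG_t(y)\|_p\lee crt^{(H-1)/2}.
\end{align}
We define $\D(z):=\bE[\Gamma(0,z)\Gamma(0,z)^\top]$.

\begin{lemm}\label{lemm:D}
One has $\D\in\mathcal C_H$, and $\D$ is $H$-H\"older continuous on the unit ball.
\end{lemm}

\begin{proof}
The H\"older continuity follows from $\Gamma(0,z)-\Gamma(0,z')=\Gamma(z',z-z')$ and \eqref{eq:Gamma}. The field $\nabla\cdot j_0$ is stationary, divergence-free and has a compactly supported covariance. Hence it has an integrable and real-analytic spectral density $S(\xi)$, which is Hermitian, non-negative and satisfies $\xi^\top S(\xi)=0$. Since the $j_n$ are independent and centered, scaling yields
\begin{align*}
\D(z)=\sum_{n\in\mathbb Z}3^{2nH}\D_0(3^{-n}z),\qquad\D_0(z):=\int_{\R^d}\frac{2(1-\cos(\xi\cdot z))}{|\xi|^2}\,S(\xi)\,\od\xi.
\end{align*}
This shows that $\D(3z)=3^{2H}\D(z)$. Differentiating under the integral sign, we see that $\D_0$ is divergence-free. The terms of the series are non-negative and their sum is locally bounded, so it converges in $L_{1,\mathrm{loc}}$ and $\D$ is divergence-free as well.

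For $e\in\R^d_0$, the analytic function $e^\top S(\xi)e\gee0$ does not vanish identically, by Assumption \ref{assum:field}\eqref{item:nondeg}. It is therefore positive a.e., and $e^\top\D(z)e\gee e^\top\D_0(z)e>0$ for $z\neq0$.
\end{proof}

\subsection{Concentration of the one-step covariance}

\begin{lemm}\label{lemm:concentration}
For $p\gee2$, $x\in\R^d$ and $0<r^2\lee h\lee1$, one has
\begin{align*}
\|Q_h(x,z)-\D(z)\|_p\lee c_p\,r^{2H}\big(r/\sqrt h\big)^{(1-H)/2}.
\end{align*}
\end{lemm}

\begin{proof}
Set $L:=(r\sqrt h)^{1/2}$, so that $r\lee L\lee\sqrt h$ and $r/L=L/\sqrt h=(r/\sqrt h)^{1/2}$.

\smallskip
\textit{Step 1: Finite range approximation.} Let $\bk^L:=\sum_{3^n\lee L}j_n$. Then
\begin{align*}
\|\bk^L(y)\|_p\lee cL^H,\qquad\|\nabla^2(\bk-\bk^L)(y)\|_p\lee cL^{H-2}.
\end{align*}
Take a smooth $\chi$ with $\chi=1$ on $\{|y|\lee1\}$ and $\chi=0$ on $\{|y|\gee2\}$, and put $\chi_L:=\chi(\cdot/L)$. Define $g^L_s$ in the same way as $g_s$, with $\chi_Lp_s$ and $\bk^L$ in place of $p_s$ and $\bk$. The entries of $\nabla(g_s-g_s^L)$ are sums of entries of
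\begin{align*}
\nabla^3\big((1-\chi_L)p_s\big)*\bk^L\quad\mbox{and}\quad\nabla p_s*\nabla^2(\bk-\bk^L).
\end{align*}
For $s\lee L^2$ the first kernel has $L_1(\R^d)$-norm at most $cL^{-3}$. It follows that
\begin{align*}
\|\nabla(g_s-g_s^L)(y)\|_p\lee cL^{H-3}+cs^{-1/2}L^{H-2}.
\end{align*}
Together with \eqref{eq:Gamma}, this shows that $\Gamma^L(y,z):=\int_0^{L^2}\delta_zg^L_s(y)\od s$ satisfies
\begin{align}\label{eq:Gamma-L}
\|\Gamma(y,z)-\Gamma^L(y,z)\|_p\lee crL^{H-1}=cr^H(r/L)^{1-H}.
\end{align}
The field $F(y):=\Gamma^L(y,z)\Gamma^L(y,z)^\top$ is stationary, its range of dependence is at most $(\ell_0+6)L$, and $\|F(y)\|_p\lee cr^{2H}$.

\smallskip
\textit{Step 2: Averaging.} Partition $\R^d$ into cubes $A$ of side length $(\ell_0+7)L$ and let $\pi_A:=\int_Ap_s(x-y)\od y$. The cubes can be split into $2^d$ families such that, within each family, the restrictions of $F$ are independent. By the Marcinkiewicz--Zygmund inequality and $\sum_A\pi_A=1$,
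\begin{align*}
\|\e^{s\Delta}F(x)-\bE F(0)\|_p\lee cr^{2H}\Big(\sum_A\pi_A^2\Big)^{1/2}\lee cr^{2H}\min\{1,(L/\sqrt s)^{d/2}\}\lee cr^{2H}L/\sqrt s.
\end{align*}
We average over $s\in[0,h]$. Using \eqref{eq:Gamma} and \eqref{eq:Gamma-L} with exponent $2p$, we replace $\delta_zG_{h-s}$ by $\Gamma^L$ in \eqref{eq:Q}, and $\bE F(0)$ by $\D(z)$. Altogether,
\begin{align*}
\|Q_h(x,z)-\D(z)\|_p\lee cr^{2H}\big[(r/\sqrt h)^{1-H}+(r/L)^{1-H}+L/\sqrt h\big],
\end{align*}
which implies the assertion.
\end{proof}

\subsection{Proof of Theorem \ref{theo:main}}
Item \eqref{item:weak} is contained in Proposition \ref{prop:representation}. Replacing $k$ by $k/\nu$ multiplies $Q_h$ by $\nu^{-2}$, so Assumption \ref{assum:averaging} is preserved. In view of Theorem \ref{theo:deterministic}, it remains to verify this assumption near an arbitrary point, on a single event of probability one.

\smallskip
\textit{Step 1: A countable family of estimates.} For $m\gee1$ choose a $3^{-6m}$-dense subset $\mathcal N_m$ of
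\begin{align*}
\{(x,z):|x|\lee m,\ 3^{-m-1}<|z|\lee3^{-m}\}
\end{align*}
with at most $cm^d3^{12md}$ points. Put $\beta:=(H-\kappa)(1-H)/4>0$. By \eqref{eq:step}, $r/\sqrt{h(z)}\asymp r^{H-\kappa}$, so Lemma \ref{lemm:concentration} gives $\|Q_{h(z)}(x,z)-\D(z)\|_p\lee c_p3^{-m(2H+2\beta)}$ on $\mathcal N_m$ for large $m$. We apply Markov's inequality with $p\beta>12d$ and the Borel--Cantelli lemma. Almost surely, for all large $m$,
\begin{align}\label{eq:net}
\max_{(x,z)\in\mathcal N_m}|Q_{h(z)}(x,z)-\D(z)|\lee3^{-m(2H+\beta)}.
\end{align}
We fix a realization for which \eqref{eq:net} and the growth bound stated after \eqref{eq:k-increments} hold. The rest of the proof is deterministic.

\smallskip
\textit{Step 2: Locality.} Let $k\in\K^{H-}$ coincide with $\bk$ on a ball $B(x_0,4\rho)$, and denote by $G^k_t$ and $Q^k_h$ the quantities built from $k$. For $t\lee h\lee1$, the Gaussian decay of the heat kernel gives $|G_t-G^k_t|\lee c\e^{-1/(ch)}$ on $B(x_0,3\rho)$, while $|G_t(y)|+|G^k_t(y)|\lee c(1+|y|)$ everywhere. We split the integral against $p_s$ in \eqref{eq:Q} according to whether $y\in B(x_0,2\rho)$ or not, and obtain
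\begin{align*}
|Q_h(x,z)-Q^k_h(x,z)|\lee c\e^{-1/(ch)},\quad x\in B(x_0,\tfrac32\rho),\ |z|\lee\rho.
\end{align*}
For $h=h(z)$ this error is $o(|z|^{2H})$.

\smallskip
\textit{Step 3: Uniformity.} By \eqref{eq:v-2} with $\gamma=H/2$, the function $Q^k_h$ is $\frac H2$-H\"older continuous on $\R^d\times\{|z|\lee1\}$, uniformly in $h\lee1$. The same is true for $\D$ by Lemma \ref{lemm:D}. Let $x\in O:=B(x_0,\rho)$ and $3^{-m-1}<|z|\lee3^{-m}$ with $m$ large. Moving $(x,z)$ to a nearest point of $\mathcal N_m$ does not change $h(z)$, and it changes $Q^k_{h(z)}-\D$ by at most $c3^{-3mH}=o(|z|^{2H})$. Combining this with \eqref{eq:net} and Step 2, we conclude that $k$ satisfies Assumption \ref{assum:averaging} on $O$. \qed

\appendix

\section{Lyapunov functions for the effective generator}\label{app:lyapunov}

Recall that $a=\frac d2-1+H>0$. The following lemma is the place where the divergence-free structure of $\D$ replaces isotropy.

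\begin{lemm}\label{lemm:lyapunov}
For $\D\in\mathcal C_H$ there are strictly positive $V,U\in C^{2,H}_{\mathrm{loc}}(\R^d_0)$ such that
\begin{align*}
V(3z)&=3^{-a}V(z),&\D:\nabla^2V&=-|z|^{2H-2-a},\\
U(3z)&=3^{2-2H}U(z),&\inf_{\R^d_0}\D:\nabla^2U&>0.
\end{align*}
In particular, $V\asymp|z|^{-a}$ and $U\asymp|z|^{2-2H}$.
\end{lemm}

\begin{proof}
\textit{Step 1: A weak solution.} Let $A:=\{1<|z|<3\}$ and $f(z):=|z|^{2H-2-a}$. Denote by $\mathcal V$ the Hilbert space of all $\varphi\in W^{1,2}_{\mathrm{loc}}(\R^d_0)$ with $\varphi(3z)=3^{-a}\varphi(z)$, equipped with the norm of $W^{1,2}(A)$. For $\varphi\in\mathcal V$,
\begin{align*}
(1-3^{-a})|\varphi(z)|=|\varphi(z)-\varphi(3z)|\lee|z|\int_1^3|\nabla\varphi(tz)|\od t\quad\mbox{a.e.},
\end{align*}
so that $\|\varphi\|_{L_2(A)}\lee c\|\nabla\varphi\|_{L_2(A)}$. By the Lax--Milgram theorem, there is a $V\in\mathcal V$ with
\begin{align}\label{eq:LM}
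\int_A\nabla\varphi\cdot\D\nabla V\,\od z=\int_Af\varphi\,\od z,\quad\varphi\in\mathcal V.
\end{align}
Testing with the negative part of $V$ shows that $V\gee0$. For $\psi\in C^\infty_c(\R^d_0)$, the function $\varphi:=\sum_n3^{an}\psi(3^n\,\cdot)$ belongs to $\mathcal V$. We insert it into \eqref{eq:LM} and substitute $y=3^nz$ in the $n$-th term. All powers of $3$ cancel because $2a+2-2H-d=0$. Hence $-\nabla\cdot(\D\nabla V)=f$ weakly on $\R^d_0$.

\smallskip
\textit{Step 2: Regularity and positivity.} The function $V$ is continuous by \cite[Theorem 8.24]{GT01}. Let $B$ be a ball with closure in $\R^d_0$. By \cite[Theorem 6.13]{GT01}, there is a $\tilde V\in C^{2,H}_{\mathrm{loc}}(B)\cap C(\bar B)$ with $\D:\nabla^2\tilde V=-f$ in $B$ and $\tilde V=V$ on $\partial B$. Since $\D$ is divergence-free, $\nabla\cdot(\D\nabla\tilde V)=\D:\nabla^2\tilde V$ in the sense of distributions. Thus $w:=V-\tilde V$ solves the homogeneous equation weakly in $B$.

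Testing with the compactly supported functions $(\pm w-\eta)^+$, $\eta>0$, gives $w=0$. So $V\in C^{2,H}_{\mathrm{loc}}(\R^d_0)$ and $\D:\nabla^2V=-f<0$. This inequality is impossible at a minimum point, and therefore $V>0$.

\smallskip
\textit{Step 3: The function $U$.} Let $q:=(2-2H)/a$ and $U:=V^{-q}$. Then $U$ has the required homogeneity, and
\begin{align*}
\D:\nabla^2U=qV^{-q-1}f+q(q+1)V^{-q-2}\,\nabla V\cdot\D\nabla V\gee qV^{-q-1}f.
\end{align*}
The right-hand side is continuous, positive and invariant under $z\mapsto3z$. Hence it is bounded away from zero.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABK26} S. Armstrong, A. Bou-Rabee, T. Kuusi, Superdiffusion and anomalous regularization in self-similar random incompressible flows, preprint, 2026.

\bibitem{BC01} R. F. Bass, Z.-Q. Chen, Stochastic differential equations for Dirichlet processes, \textit{Probab. Theory Related Fields} 121, 2001, 422--446.

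\bibitem{BGK98} D. Bernard, K. Gaw\k{e}dzki, A. Kupiainen, Slow modes in passive advection, \textit{J. Stat. Phys.} 90, 1998, 519--569.

\bibitem{CHR26} M. Colombo, E. Hess-Childs, K. Rowan, Effective Lagrangian regularity and the uniqueness threshold for random H\"older velocity fields, 2026. arXiv:2608.05931.

\bibitem{DD16} F. Delarue, R. Diel, Rough paths and 1d SDE with a time dependent distributional drift: application to polymers, \textit{Probab. Theory Related Fields} 165, 2016, 1--63.

\bibitem{FIR17} F. Flandoli, E. Issoglio, F. Russo, Multidimensional stochastic differential equations with distributional drift, \textit{Trans. Amer. Math. Soc.} 369, 2017, 1665--1688.

\bibitem{Ge05} S. Geiss, Weighted BMO and discrete time hedging within the Black-Scholes model, \textit{Probab. Theory Related Fields} 132, 2005, 13--38.

\bibitem{GT01} D. Gilbarg, N. S. Trudinger, \textit{Elliptic partial differential equations of second order}, Springer, Berlin, 2001.

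\bibitem{GP24} L. Gr\"afner, N. Perkowski, Weak well-posedness of energy solutions to singular SDEs with supercritical distributional drift, preprint, 2024.

\bibitem{HZ23} Z. Hao, X. Zhang, SDEs with supercritical distributional drifts, preprint, 2023.

\bibitem{HR26} E. Hess-Childs, K. Rowan, Sharp pathwise nonuniqueness for additive SDEs, 2026. arXiv:2604.23883.

\bibitem{KP79} H. Kesten, G. C. Papanicolaou, A limit theorem for turbulent diffusion, \textit{Comm. Math. Phys.} 65, 1979, 97--128.

\bibitem{Kr68} R. H. Kraichnan, Small-scale structure of a scalar field convected by turbulence, \textit{Phys. Fluids} 11, 1968, 945--953.

\bibitem{KP91} T. G. Kurtz, P. Protter, Weak limit theorems for stochastic integrals and stochastic differential equations, \textit{Ann. Probab.} 19, 1991, 1035--1070.

\bibitem{LR02} Y. Le Jan, O. Raimond, Integration of Brownian vector fields, \textit{Ann. Probab.} 30, 2002, 826--873.

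\bibitem{LZ26} D. Luo, G. Zhao, Strong solvability and its failure for critical SDEs, 2026. arXiv:2610.41128.

\bibitem{Ro24} K. Rowan, On anomalous diffusion in the Kraichnan model and correlated-in-time variants, \textit{Arch. Ration. Mech. Anal.} 248, 2024.

\bibitem{Th20} N. T. Thuan, Explicit F\"ollmer--Schweizer decomposition and discretization with jump correction in exponential L\'evy models, arXiv preprint, 2020.

\bibitem{Ve81} A. Yu. Veretennikov, On strong solutions and explicit formulas for solutions of stochastic integral equations, \textit{Math. USSR Sb.} 39, 1981, 387--403.

\bibitem{Zv74} A. K. Zvonkin, A transformation of the phase space of a diffusion process that removes the drift, \textit{Math. USSR Sb.} 22, 1974, 129--149.

\end{thebibliography}

\end{document}
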